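# Optimal Selection of Generative Models in Wasserstein Distances of Any Order

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies the problem of choosing, from $n$ observations, a generative model that is close to the data distribution in the Wasserstein distance $W_p$. For total variation and Hellinger losses, classical theory bounds the risk of such a choice in terms of the number of candidates. These arguments do not carry over to $W_p$ with $p>1$. We determine, up to constants, the optimal risk of selecting among $e^N$ Lipschitz push-forwards of the uniform distribution on $[0,1]^d$, for all $d\ge3$, $1\le p<\infty$ and $1\le N\le n$. The rate changes at the Sobolev exponent $2d/(d-2)$. It is attained by inverting each generator on the sample and testing the resulting codes in the latent space. As a consequence, the minimax $W_2$ rate for $\beta$-smooth generators is $n^{-\beta/(2\beta+d-2)}$, with no assumption on injectivity, support or density. The same rate holds for every $p<2d/(d-2)$. For every $p>2d/(d-2)$, it fails when $\beta$ is large.

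## 1 Introduction

Many generative models produce examples by applying a map $g$ to a simple latent variable. The resulting distribution is typically singular, and its support may fold, intersect itself or change dimension. Two nearly identical generators can then be at maximal Hellinger distance. Precision is therefore usually measured in a Wasserstein distance, and $W_2$ is a standard choice in sampling and optimal transport. However, the statistical theory for general push-forward models is mostly restricted to $W_1$. We address two questions about $p>1$.

The first is *hypothesis selection*: given $e^N$ generators and $n$ observations, how well can one compete with the best generator? In total variation, one can achieve three times the best error plus $O(\sqrt{N/n})$ (Yatracos, 1985; Devroye & Lugosi, 2001). For arbitrary distributions, the analogous claim in $W_p$ is false. Indeed, the Bernoulli laws with parameters $\frac12\pm\frac14n^{-1/2}$ cannot be reliably distinguished, yet their distance is of order $n^{-1/(2p)}$. A better bound has to exploit the latent structure.

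The second is the *minimax rate for smooth generators*. Suppose that $g$ is only known to be $\beta$-Hölder, with $\beta\ge1$ and latent dimension $d\ge3$. The $W_1$ rate is $n^{-\beta/(2\beta+d-2)}$ up to logarithms (Stéphanovitch et al., 2024). In $W_2$, the best bounds we know of are the square root of this rate and the rate $n^{-1/d}$ of the empirical distribution. For $d\ge4$, neither is faster than $n^{-1/4}$, however smooth $g$ is.

**Contributions.** Our starting point is an idea of Vardanyan et al. (2024). They use a Lipschitz left inverse $h$ of the generator to turn observations into codes $h(X_i)$, and compare these codes with the uniform distribution through test functions on the latent cube. This shows that such a generator stays at distance at least of order $n^{-1/d}$ from the empirical distribution.

We use the same passage to the latent space to obtain upper bounds. For this purpose, the inverse is needed only at the observations, so it can be replaced by a choice of codes, even if $g$ is not injective. Moreover, two latent test functions per pair of generators suffice. We obtain the following results.

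- An oracle inequality in $W_p$ with leading constant 3 and a remainder of optimal order, for all $p$ and $N$ (Theorem 1). For $p=2$, we also give a bound that depends on no dimension (Proposition 1).
- The minimax rate for smooth generators, without logarithmic factors, for every $p<2d/(d-2)$ (Theorem 2). This range contains $p=2$ in every dimension $d\ge3$.
- An example showing that $2d/(d-2)$ cannot be replaced by a larger threshold valid for all $\beta$ (Theorem 3).

**Prior work.** Estimation by pairwise tests goes back to Le Cam (1973), Birgé (1983) and Yatracos (1985). Baraud (2021) extends it to other losses, including $W_1$ on an interval. For push-forward models, Schreuder et al. (2021) and Vardanyan et al. (2024) obtain the $W_1$ rate $n^{-1/d}$. Lee et al. (2022) restrict the discriminators to optimal potentials between pairs of generators, and prove the lower bound $n^{-\beta/(2\beta+d-2)}$; see also Tang & Yang (2023). Stéphanovitch et al. (2024) attain this bound up to logarithms with the same discriminators. These upper bounds use that $W_1$ is an integral probability metric. As Lee et al. point out, this representation is unavailable for $p>1$.

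For $p>1$, the rate $n^{-\beta/(2\beta+d-2)}$ is known for $(\beta-1)$-smooth densities bounded away from zero, on a cube (Niles-Weed & Berthet, 2022) or on a closed manifold of positive reach (Divol, 2022). The recent conditional results of Park et al. (2026) also assume density bounds when $p>1$. Chakraborty et al. (2026) dispense with such assumptions, but their rates depend on an intrinsic dimension and do not exploit smoothness.

Our criterion has the form of a Wasserstein autoencoder (Tolstikhin et al., 2018; Patrini et al., 2019), with a new latent penalty. Chakraborty & Bartlett (2024) analyze the usual penalties. The Sobolev bound in Lemma 1 is related to known comparisons of $W_2$ with negative Sobolev norms (Peyre, 2018).

**Notation.** Let $I=[0,1]^d$, let $\mathcal U_d$ be the uniform distribution on $I$, and let $P_g=g\sharp\,\mathcal U_d$ for $g:I\to\mathbb R^D$. We fix $p\in[1,\infty)$, with conjugate exponent $q$, and set $p^*=2d/(d-2)$ for $d\ge3$. The norm $\|\cdot\|$ is Euclidean, $\|\cdot\|_q$ is the norm of $L^q(\mathcal U_d)$, and $[x]_-=\max(-x,0)$. For a tuple $\mathbf z=(z_1,\dots,z_n)$, we write
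$$|\mathbf z|_p=\Big(\frac1n\sum_{i=1}^n\|z_i\|^p\Big)^{1/p},\qquad g(\mathbf z)=(g(z_i))_{i\le n},\qquad \bar f(\mathbf z)=\frac1n\sum_{i=1}^nf(z_i).$$
The set $\mathcal S_q$ consists of the Lipschitz functions $f:I\to\mathbb R$ with $\int f=0$ and $\|\nabla f\|_q\le1$. The sample $\mathbf X$ is i.i.d. from a distribution $P^*$ with finite $p$-th moment, and $\mathbf U$ is an i.i.d. sample from $\mathcal U_d$. Unless stated otherwise, the constants $c,C>0$ depend only on $d$ and $p$.

## 2 Empirical Risk with a Latent Penalty

Let $\mathcal G$ be a finite set of $L$-Lipschitz maps from $I$ to $\mathbb R^D$. The next lemma, proved in Appendix A.1, provides our test functions. They are normalized Kantorovich potentials on the latent cube.

**Lemma 1.** *Let $g,g'\in\mathcal G$ and $w=W_p(P_g,P_{g'})>0$. There exist $f,f'\in\mathcal S_q$ such that*
$$w^p+pLw^{p-1}\big(f(u)+f'(v)\big)\le\|g(u)-g'(v)\|^p\qquad\text{for all }u,v\in I.\tag{1}$$

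Fix such functions for each unordered pair with $w>0$. Let $\mathcal F$ consist of all these functions and the zero function, so that $|\mathcal F|\le|\mathcal G|^2$. For codes $\mathbf z\in I^n$, define
$$\operatorname{pen}(\mathbf z)=\max_{f\in\mathcal F}\ \min_{\mathbf y\in I^n}\Big\{|\mathbf z-\mathbf y|_p+p\,[\bar f(\mathbf y)]_-\Big\}.\tag{2}$$
The learned generator is
$$\hat g_n\in\arg\min_{g\in\mathcal G}\hat L_n(g),\qquad \hat L_n(g)=\min_{\mathbf z\in I^n}\Big\{|\mathbf X-g(\mathbf z)|_p+L\operatorname{pen}(\mathbf z)\Big\}.\tag{3}$$
The minima are attained by continuity and compactness. Ties in $\mathcal G$ are broken in a fixed order.

The first term in (3) asks the codes to invert $g$ on the sample. If $g$ has a left inverse $h$ and the data lie in its range, this term vanishes at $z_i=h(X_i)$. The second term asks the codes to look uniform to the functions in $\mathcal F$. These functions can have tall spikes, and the minimum over $\mathbf y$ allows a few codes to be moved away from them.

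**Lemma 2.** *For any data and any $g,g'\in\mathcal G$, we have $W_p(P_g,P_{g'})\le\hat L_n(g)+\hat L_n(g')$. Consequently,*
$$\mathbb E\,W_p(P_{\hat g_n},P^*)\le3\min_{g\in\mathcal G}W_p(P_g,P^*)+2L\,\mathbb E\operatorname{pen}(\mathbf U).\tag{4}$$

*Proof.* Assume $w=W_p(P_g,P_{g'})>0$, and let $f,f'\in\mathcal F$ satisfy (1). Let $\mathbf z,\mathbf z'$ be optimal in (3) for $g,g'$. Let $\mathbf y,\mathbf y'$ attain the inner minimum in (2) for $(\mathbf z,f)$ and $(\mathbf z',f')$. Set
$$A=|g(\mathbf y)-g'(\mathbf y')|_p,\qquad B=pL\big([\bar f(\mathbf y)]_-+[\bar f'(\mathbf y')]_-\big).$$
Averaging (1) over the pairs $(y_i,y_i')$ gives $w^p\le A^p+w^{p-1}B$. If $w>A$, then $A^p\le w^{p-1}A$. Hence $w\le A+B$ in all cases. The first claim now follows from
$$A\le L|\mathbf y-\mathbf z|_p+|g(\mathbf z)-\mathbf X|_p+|\mathbf X-g'(\mathbf z')|_p+L|\mathbf z'-\mathbf y'|_p.$$

Next, fix $g\in\mathcal G$ and set $\sigma=W_p(P_g,P^*)$. We can realize $(X_i,U_i)$ as i.i.d. pairs with $\mathbb E\|X_i-g(U_i)\|^p=\sigma^p$. Taking $\mathbf z=\mathbf U$ in (3) gives $\mathbb E\hat L_n(g)\le\sigma+L\,\mathbb E\operatorname{pen}(\mathbf U)$. By the first claim, $W_p(P_{\hat g_n},P^*)\le2\hat L_n(g)+\sigma$, and (4) follows. ∎

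The last term of (4) involves only uniform points in a cube and finitely many Sobolev functions. The geometry of the supports plays no further role.

## 3 Main Result: The Optimal Risk of Selection

Throughout this section, $|\mathcal G|\le e^N$ for a real number $N\ge1$.

### 3.1 Warm-up: A Dimension-Free Bound ($p=2$)

**Proposition 1.** *For $p=2$ and all $d,D,n\ge1$,*
$$\mathbb E\,W_2(P_{\hat g_n},P^*)\le3\min_{g\in\mathcal G}W_2(P_g,P^*)+6L\sqrt{N/n}.$$

Since this bound does not depend on $d$, it extends to Gaussian latent variables by the central limit theorem.

**Corollary 1.** *Let $\gamma$ be the standard Gaussian law on $\mathbb R^d$, and let $\mathcal G$ consist of at most $e^N$ maps $\mathbb R^d\to\mathbb R^D$ that are $L$-Lipschitz. There is an estimator $\hat g\in\mathcal G$ such that, for every $P^*$,*
$$\mathbb E\,W_2(\hat g\sharp\gamma,P^*)\le3\min_{g\in\mathcal G}W_2(g\sharp\gamma,P^*)+21L\sqrt{N/n}.$$

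### 3.2 The Case of General $p$

For fixed $d$, the dependence on $N$ in Proposition 1 can be improved. For $d\ge3$ and $1\le N\le n$, set $\ell=\min\{N,\log(en/N)\}$ and
$$r_p(n,N)=\begin{cases}N^{1/2-1/d}\,n^{-1/2},&p<p^*,\\[2pt] (\ell/n)^{1/d}\,(N/n)^{1/p},&p\ge p^*.\end{cases}$$

**Theorem 1.** *Let $d\ge3$, $1\le p<\infty$ and $1\le N\le n$.*

*(a) For every set $\mathcal G$ of at most $e^N$ maps $I\to\mathbb R^D$ that are $L$-Lipschitz, and every $P^*$,*
$$\mathbb E\,W_p(P_{\hat g_n},P^*)\le3\min_{g\in\mathcal G}W_p(P_g,P^*)+CL\,r_p(n,N).$$

*(b) If $D\ge d$, there is such a set $\mathcal G$ for which every estimator $\hat P$ satisfies*
$$\max_{g\in\mathcal G}\mathbb E_{P_g}W_p(\hat P,P_g)\ge cL\,r_p(n,N).$$

*Remark 1.* The bounds do not depend on $D$. At $N=n$, both regimes give $n^{-1/d}$, and the rate is faster whenever $N=o(n)$. For a bounded number of candidates, the rate is $n^{-1/2}$ if $p\le p^*$ and $n^{-1/d-1/p}$ otherwise.

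*Remark 2.* The generators in (b) have $(3/L)$-Lipschitz left inverses. Thus, assuming left-invertibility does not improve the worst-case rate of selection.

## 4 Precision for Smooth Generators

For $\beta\ge1$, let $\mathcal G^\beta_L$ be the set of $L$-Lipschitz maps $I\to\mathbb R^D$ whose coordinates have $\beta$-Hölder norm at most $L$. These maps may have degenerate differentials and need not be injective. Define the minimax risk
$$\mathfrak R_{n,p}=\inf_{\hat P}\sup_{g\in\mathcal G^\beta_L}\mathbb E_{P_g}W_p(\hat P,P_g).$$
In this section, $D\ge d\ge3$, the radius $L$ exceeds a constant depending on $d$ and $\beta$, and $c,C$ may also depend on $\beta,L,D$.

**Theorem 2.** *If $1\le p<p^*$, and in particular if $p=2$, then*
$$c\,n^{-\beta/(2\beta+d-2)}\le\mathfrak R_{n,p}\le C\,n^{-\beta/(2\beta+d-2)}.\tag{5}$$
*More precisely, the estimator (3) over a suitable finite subset of $\mathcal G^\beta_L$ satisfies, for every $P^*$,*
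$$\mathbb E\,W_p(P_{\hat g_n},P^*)\le3\inf_{g\in\mathcal G^\beta_L}W_p(P_g,P^*)+C\,n^{-\beta/(2\beta+d-2)}.$$

The lower bound in (5) is known (Lee et al., 2022), and the upper bound is the new part. The oracle inequality also covers noisy data: additive noise with $L^p$ norm at most $\sigma$ increases the bound by at most $3\sigma$.

For densities bounded below on a closed manifold of positive reach, the rate (5) holds for all finite $p$ (Divol, 2022). For general smooth generators, it does not.

**Theorem 3.** *If $p^*\le p<\infty$ and $n\ge2$, then*
$$c\,n^{-(\frac1d+\frac1p)}\le\mathfrak R_{n,p}\le C(\log n)^{1/d}\,n^{-(\frac1d+\frac1p)\frac{\beta p}{\beta p+d}}.$$
*The lower bound also holds for $p=\infty$. If the generators are required to be $\beta$-Hölder on the torus $\mathbb R^d/\mathbb Z^d$, the minimax risk is still at least $c\,n^{-(2/d+1/p)}$.*

*Remark 3.* At $p=p^*$, the upper bound matches the rate in (5) up to the factor $(\log n)^{1/d}$. For $p>p^*$, we have $1/d+1/p<1/2$, so (5) fails once $\beta$ is large. In $W_\infty$, no amount of smoothness gives a rate faster than $n^{-1/d}$. The last claim of the theorem shows that, for $d\ge5$ and large $p$ and $\beta$, the rate (5) fails even when the latent space has no boundary.

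## 5 Summary, Conclusion and Limitations

We have determined the optimal risk of selecting among Lipschitz generators in every $W_p$ with finite $p$. This gave the minimax $W_2$ rate for smooth generators without geometric assumptions. Both results rest on inverting the generators on the sample and carrying out all tests in the latent space.

**Limitations.** For the Hölder class with $\beta>1$, we do not determine the exact exponent when $p^*<p<\infty$, although the two exponents in Theorem 3 agree in the limit $\beta\to\infty$. A logarithmic gap remains at $p=p^*$. The estimator solves a transport problem for each pair of candidates, so it is not computationally efficient for exponentially large classes. Finally, the parameters $d$, $\beta$ and $L$ are assumed to be known.

# Appendix

## A Proofs of the upper bounds for selection

### A.1 Proof of Lemma 1

Let $\mathsf c(u,v)=\|g(u)-g'(v)\|^p$. By disintegration, every coupling of $P_g$ and $P_{g'}$ is the image under $(g,g')$ of a coupling of $\mathcal U_d$ with itself. Hence $w^p$ is the optimal transport cost from $\mathcal U_d$ to $\mathcal U_d$ for the cost $\mathsf c$.

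Kantorovich duality (Villani, 2009, Theorem 5.10) provides an optimal coupling $\pi$ and functions $a,b$ with $a(u)+b(v)\le\mathsf c(u,v)$ everywhere, and with equality $\pi$-almost everywhere. These functions can be chosen as $\mathsf c$-transforms of each other. They are then Lipschitz, because $\mathsf c$ is Lipschitz on $I^2$. Moreover, $\int a+\int b=w^p$.

Let $(u,v)$ be a point of equality, and set $\delta=\|g(u)-g'(v)\|$. For all $u'\in I$,
$$a(u')-a(u)\le\mathsf c(u',v)-\mathsf c(u,v)\le(\delta+L\|u'-u\|)^p-\delta^p.$$
If $u$ is an interior point at which $a$ is differentiable, this gives $\|\nabla a(u)\|\le pL\delta^{p-1}$. By Rademacher's theorem, this bound holds $\pi$-almost everywhere. Taking the $L^q(\pi)$ norm yields $\|\nabla a\|_q\le pLw^{p-1}$, and the same holds for $b$. The functions
$$f=\frac{a-\int a}{pLw^{p-1}},\qquad f'=\frac{b-\int b}{pLw^{p-1}}$$
belong to $\mathcal S_q$ and satisfy (1). ∎

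### A.2 Proofs of Proposition 1 and Corollary 1

For $f\in\mathcal F$, let $A_f=\{\mathbf y\in I^n:\bar f(\mathbf y)\ge-n^{-1/2}\}$. The Poincaré inequality on the cube gives $\|f\|_2^2\le\pi^{-2}$. By Chebyshev's inequality, $\mathbb P(\mathbf U\in A_f)\ge1/2$.

Concentration on the cube $[0,1]^{nd}$ (Ledoux, 2001, Proposition 2.8) then gives $\mathbb P(\operatorname{dist}(\mathbf U,A_f)\ge x)\le e^{-\pi x^2}$ for the Euclidean distance. By the union bound,
$$\mathbb E\max_{f\in\mathcal F}\operatorname{dist}^2(\mathbf U,A_f)\le\int_0^\infty\min(1,e^{2N-\pi x})\,dx=\frac{2N+1}{\pi}\le N.$$
Taking for $\mathbf y$ in (2) the point of $A_f$ nearest to $\mathbf U$, we obtain $\mathbb E\operatorname{pen}(\mathbf U)\le(\sqrt N+2)/\sqrt n\le3\sqrt{N/n}$. Proposition 1 follows from (4).

For the corollary, define $S_m:I^m\to\mathbb R^d$ by $S_m(u_1,\dots,u_m)=\sqrt{12/m}\,\sum_j(u_j-u^\circ)$, where $u^\circ$ is the center of $I$. This map is $\sqrt{12}$-Lipschitz. By the central limit theorem and the equality of second moments, $\varepsilon_m=W_2(S_m\sharp\,\mathcal U_{dm},\gamma)$ tends to zero. Proposition 1, applied to the maps $g\circ S_m$, gives the claimed inequality with remainder $4L\varepsilon_m+6\sqrt{12}\,L\sqrt{N/n}$. Since $6\sqrt{12}<21$, it suffices to take $m$ large. ∎

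### A.3 Proof of Theorem 1(a)

By (4), it suffices to prove that, for every $\mathcal F\subset\mathcal S_q$ with $|\mathcal F|\le e^{2N}$,
$$\mathbb E\operatorname{pen}(\mathbf U)\le C\,r_p(n,N).\tag{6}$$
Increasing $p$ enlarges $\mathcal S_q$ and increases the penalty (2), while $r_p$ is constant on $[1,p^*)$. We may therefore assume $p>2$, so that $1<q<2$.

Write $\nu_n(\varphi)=\bar\varphi(\mathbf U)-\int\varphi$. We use two standard consequences of Bernstein's inequality (van der Vaart, 1998, Lemmas 19.32 and 19.33). Consider at most $e^{2N}$ functions with $\|\varphi\|_2\le v$ and $\|\varphi\|_\infty\le B$. Then, with a universal constant $C$,
$$\mathbb E\max_\varphi|\nu_n(\varphi)|\le C\big(v\sqrt{N/n}+BN/n\big),\tag{7}$$
$$\big(\mathbb E|\nu_n(\varphi)|^\rho\big)^{1/\rho}\le C\big(v\sqrt{\rho/n}+B\rho/n\big)\quad\text{for all }\rho\ge1.\tag{8}$$
Set $K_j=2^{jd}$, and let $J\ge0$ be the largest integer with $K_J\le n/\ell$. Let $E_Jf$ be obtained by averaging $f$ on each dyadic cube of side $2^{-J}$.

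**Step 1: fine scales.** Fix $f\in\mathcal F$ and let $R=f-E_Jf$. The Poincaré inequality on each cube gives $\|R\|_q\le\varepsilon$, where $\varepsilon=C2^{-J}$. Set
$$\tau=\varepsilon(n/N)^{1/q},\qquad R^\circ=R\,\mathbf 1\{|R|\le\tau\}.$$
Since $\int R=0$ and $q<2$, we have
$$\mathcal U_d(|R|>\tau)\le N/n,\qquad\|R^\circ\|_2^2\le\tau^2N/n,\qquad\Big|\int R^\circ\Big|\le\tau N/n.\tag{9}$$

If $|R(U_i)|\le\tau$, set $y_i=U_i$. Otherwise, let $y_i$ be a point in the closure of the dyadic cube of $U_i$ with $f(y_i)=E_Jf(U_i)$. Such a point exists because $f$ is continuous. Then
$$\bar f(\mathbf y)=\nu_n(E_Jf)+\nu_n(R^\circ)+\int R^\circ,$$
$$|\mathbf U-\mathbf y|_p\le\sqrt d\,2^{-J}\Big(\frac1n\sum_i\mathbf 1\{|R(U_i)|>\tau\}\Big)^{1/p}.$$
By (7) and (9), the expected maximum over $f$ of the last average is at most $CN/n$. Similarly,
$$\mathbb E\max_f\Big(|\nu_n(R^\circ)|+\Big|\int R^\circ\Big|\Big)\le C\tau N/n=C\varepsilon(N/n)^{1/p}.$$
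Using Jensen's inequality and $2^{-J}\le2(\ell/n)^{1/d}$, we arrive at
$$\mathbb E\operatorname{pen}(\mathbf U)\le C(\ell/n)^{1/d}(N/n)^{1/p}+p\,\mathbb E\max_f|\nu_n(E_Jf)|.\tag{10}$$

Set $\kappa=\frac12-\frac1d-\frac1p$, which is negative exactly when $p<p^*$. If $\kappa\ge0$, the first term of (10) equals $Cr_p(n,N)$. If $\kappa<0$, it equals $C\ell^{1/d}(N/n)^{|\kappa|}r_p(n,N)$, and the extra factor is bounded because $\ell\le\log(en/N)$. It remains to bound the second term, which vanishes if $J=0$.

**Step 2: a bound for sparse Haar expansions.** Let $(\psi_\lambda)$ be the orthonormal Haar system of mean-zero functions on $I$. Each dyadic cube $Q$ carries $2^d-1$ of them, and they satisfy $|\psi_\lambda|=|Q|^{-1/2}\mathbf 1_Q$. Write $\theta_\lambda(f)=\int f\psi_\lambda$ and $\xi_\lambda=\nu_n(\psi_\lambda)$. Let $\Lambda_j$ index the functions whose cube has side larger than $2^{-j}$. Then
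$$|\Lambda_j|\le K_j,\qquad\sum_{\lambda\in\Lambda_j}|\psi_\lambda|\le C\sqrt{K_j},\qquad\nu_n(E_Jf)=\sum_{\lambda\in\Lambda_J}\theta_\lambda(f)\xi_\lambda.$$

**Lemma 3.** *Let $j\le J$, $K=K_j$ and $\Lambda\subset\Lambda_j$. Suppose that, for all $f\in\mathcal F$ and all $i$, the $i$-th largest of the numbers $|\theta_\lambda(f)|$, $\lambda\in\Lambda$, is at most $Ai^{-1/q}$. With $\ell_K=\min\{N,\log(e+K/N)\}$, we have*
$$\mathbb E\max_{f\in\mathcal F}\Big|\sum_{\lambda\in\Lambda}\theta_\lambda(f)\xi_\lambda\Big|\le CA\,\min(K,N)^{1/p}\,\ell_K^{1/2-1/p}\,n^{-1/2}.$$

*Proof.* We have $1\le\ell_K\le2\ell$, hence $K\ell_K\le2n$. Take $\rho=2p\ell_K$ and set $\Xi=(\sum_{\lambda\in\Lambda}|\xi_\lambda|^\rho)^{1/\rho}$. By (8), $\mathbb E\,\Xi\le CK^{1/\rho}\sqrt{\ell_K/n}$.

The $i$-th largest $|\xi_\lambda|$ is at most $i^{-1/\rho}\,\Xi$. By the rearrangement inequality, the $k\ge1$ largest coefficients of any $f$ contribute at most
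$$A\,\Xi\sum_{i\le k}i^{-1/q-1/\rho}\le2pA\,\Xi\,k^{1/p-1/\rho}.$$
This bound does not depend on $f$, and its expectation is at most
$$CA\,k^{1/p}(K/k)^{1/\rho}\sqrt{\ell_K/n}.\tag{11}$$
If $K\le N$, then $\ell_K\le2$, and the choice $k=K$ proves the lemma.

Suppose that $K>N$, and take $k=\lceil N/\ell_K\rceil-1$. If $k\ge1$, then $\ell_K=\log(e+K/N)$ and $N/(2\ell_K)\le k\le N/\ell_K$. Hence $K/k\le2\ell_Ke^{\ell_K}\le e^{2\ell_K}$, and (11) is at most $CA(N/\ell_K)^{1/p}\sqrt{\ell_K/n}$. If $k=0$, this contribution is absent.

The coefficients of rank larger than $k$ define a function $\varphi_f=\sum\theta_\lambda(f)\psi_\lambda$. Since $q<2$ and $k+1\ge N/\ell_K$,
$$\|\varphi_f\|_2\le CA(N/\ell_K)^{1/p-1/2},\qquad\|\varphi_f\|_\infty\le CA(N/\ell_K)^{1/p-1}\sqrt K.$$
By (7),
$$\mathbb E\max_f|\nu_n(\varphi_f)|\le CA(N/\ell_K)^{1/p}\big(\sqrt{\ell_K/n}+\ell_K\sqrt K/n\big).$$
The inequality $K\ell_K\le2n$ completes the proof. ∎

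**Step 3: Haar coefficients of the test functions.** For $f\in\mathcal S_q$ and a dyadic cube $Q$, set $b_Q=|Q|^{-1/p}\int_Q\|\nabla f\|$. If $\psi_\lambda$ is carried by $Q$, the $L^1$ Poincaré inequality gives
$$|\theta_\lambda(f)|\le C|Q|^{-1/2+1/d}\int_Q\|\nabla f\|=C|Q|^{-\kappa}b_Q.\tag{12}$$

*Case $p<p^*$.* By Hölder's inequality, $\sum b_Q^q\le1$ over the cubes of any fixed size. Thus Lemma 3 applies to $\Lambda_j\setminus\Lambda_{j-1}$ with $A=CK_j^\kappa$. Summing over $j\le J$ gives
$$\mathbb E\max_f|\nu_n(E_Jf)|\le\frac C{\sqrt n}\Big(\sum_{K_j\le N}K_j^{1/2-1/d}+N^{1/p}\sum_{K_j>N}K_j^\kappa\log^{1/2}(e+K_j/N)\Big).$$
Since $d\ge3$ and $\kappa<0$, the right side is at most $CN^{1/2-1/d}n^{-1/2}$.

*Case $p\ge p^*$.* We treat all scales together, using a weak-type bound of the kind found in Cohen et al. (1999). Let $G$ be the dyadic maximal function of $\|\nabla f\|$. Doob's inequality gives $\|G\|_q\le p$. If $b_Q>x$, then $|Q|^{-1}<(G(u)/x)^q$ for all $u\in Q$. Summing a geometric series, we get
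$$\#\{Q:b_Q>x\}=\int_I\sum_{Q\ni u}\frac{\mathbf 1\{b_Q>x\}}{|Q|}\,du\le2\int_I(G/x)^q\le2p^qx^{-q}.$$
In view of (12) and $\kappa\ge0$, Lemma 3 applies to $\Lambda_J$ with $A=C(n/\ell)^\kappa$. Since $\ell_{K_J}\le2\ell$, it yields
$$\mathbb E\max_f|\nu_n(E_Jf)|\le C(n/\ell)^\kappa N^{1/p}\ell^{1/2-1/p}n^{-1/2}=C(\ell/n)^{1/d}(N/n)^{1/p}.$$
In both cases, (6) follows from (10). ∎

## B Proof of the lower bound for selection

### B.1 A family of perturbations of the identity

Fix a smooth, nonzero function $\zeta\ge0$ supported in $[1/4,3/4]^d$, with $\|\nabla\zeta\|_\infty\le1/2$. Let $m,k\ge1$ and $M\ge2$ be integers with $kM\le m^d$, and set $t=1/m$. In the regular grid of side $t$, choose distinct cubes $x_{i,a}+tI$, for $i\le k$ and $a\le M$. For $\eta\in(0,1]$ and $\omega\in\{1,\dots,M\}^k$, define
$$g_\omega(u)=u+\eta t\sum_{i=1}^k\zeta\Big(\frac{u-x_{i,\omega_i}}t\Big)\mathbf e_1,$$
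where $\mathbf e_1$ is the first basis vector and $\mathbb R^d$ is viewed as a subspace of $\mathbb R^D$. We call the cubes $x_{i,\omega_i}+tI$ active, and write $P_\omega=P_{g_\omega}$.

The map $g_\omega$ is $\frac32$-Lipschitz and has a 2-Lipschitz inverse. It is increasing along lines parallel to $\mathbf e_1$, and it is the identity outside the central subcubes of side $t/2$. Hence it maps each grid cube, and each central subcube, onto itself. The density of $P_\omega$ is at least $2/3$, differs from 1 by at most $\eta$, and equals 1 outside the active cubes.

**Lemma 4.** *If $n\eta^2t^d\le(\log M)/30$, then every estimator satisfies*
$$\max_\omega\mathbb E_{P_\omega}W_p(\hat P,P_\omega)\ge c\,\eta t\,(kt^d)^{1/p}.$$

*Proof.* Suppose that $\omega$ and $\omega'$ differ in $j$ coordinates. Let $S$ be the union of the $j$ cubes that are active for $\omega$ but not for $\omega'$. Fix a smooth function $\Phi$ with compact support in $(0,1)^d$ that equals the first coordinate on $[1/4,3/4]^d$. Define $F(x)=t\,\Phi((x-x_0)/t)$ on each cube $x_0+tI$ of $S$, and $F=0$ elsewhere. Then
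$$\int F\,d(P_\omega-P_{\omega'})=j\eta t^{d+1}\int\zeta.$$
The function $F$ is $C$-Lipschitz, and both measures give mass $jt^d$ to $S$. By Hölder's inequality under an optimal coupling, the left side is at most $CW_p(P_\omega,P_{\omega'})(2jt^d)^{1/q}$. Therefore
$$W_p(P_\omega,P_{\omega'})\ge c\,\eta t\,(jt^d)^{1/p}\ge c\,\eta t\,(kt^d)^{1/p}\,j/k.\tag{13}$$

If $j=1$, the $\chi^2$ divergence between $P_\omega$ and $P_{\omega'}$ is at most $3\eta^2t^d$. The Kullback–Leibler divergence between the laws of the samples is then at most $0.1\log M$. Among $M$ hypotheses with this pairwise bound, every test has average error at least $1/4$. This follows from Pinsker's inequality for $M=2$, and from Fano's inequality for $M\ge3$.

Draw $\omega$ uniformly, and let $\hat\omega$ minimize $W_p(\hat P,P_{\hat\omega})$. Conditioning on all coordinates but the $i$-th gives $\mathbb P(\hat\omega_i\ne\omega_i)\ge1/4$. Since $W_p(\hat P,P_\omega)\ge\frac12W_p(P_{\hat\omega},P_\omega)$, the claim follows from (13). ∎

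### B.2 Proof of Theorem 1(b)

For $p<p^*$, take
$$M=2,\qquad k=\lfloor N\rfloor,\qquad m=\lceil(2N)^{1/d}\rceil,\qquad\eta=\tfrac17\sqrt{N/n}.$$
For $p\ge p^*$, take
$$M=\lfloor e^\ell\rfloor,\qquad k=\lfloor N/\ell\rfloor,\qquad m=\lceil(en/\ell)^{1/d}\rceil,\qquad\eta=\tfrac17.$$
In the second case, $\log M\ge\ell/2$ and $M\le en/N$. In both cases, $M^k\le e^N$, $kM\le m^d$ and $n\eta^2t^d\le(\log M)/30$. Lemma 4 gives the lower bound $c\,r_p(n,N)$. Multiplying the maps by $2L/3$ completes the proof. ∎

## C Proofs for smooth generators

### C.1 Proof of Theorem 2 and of the upper bound in Theorem 3

The metric entropy of $\mathcal G^\beta_L$ in the supremum norm is at most $C\varepsilon^{-d/\beta}$ at scale $\varepsilon$ (Kolmogorov & Tikhomirov, 1959). Thus, for every $N\in[1,n]$, this class contains a $CN^{-\beta/d}$-net with at most $e^N$ elements. Since $W_p(P_g,P_{g'})\le\sup\|g-g'\|$, Theorem 1(a) applied to this net gives
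$$\mathbb E\,W_p(P_{\hat g_n},P^*)\le3\inf_{g\in\mathcal G^\beta_L}W_p(P_g,P^*)+CN^{-\beta/d}+Cr_p(n,N).$$
Both upper bounds follow by choosing $N=n^{d/(2\beta+d-2)}$ if $p<p^*$, and $N=n^{(p+d)/(\beta p+d)}$ otherwise.

For the lower bound in (5), apply Lemma 4 with $M=2$, $m=\lceil2n^{1/(2\beta+d-2)}\rceil$, $k=\lfloor m^d/2\rfloor$ and $\eta=t^{\beta-1}/7$. With this choice, the Hölder norms of the maps $g_\omega$ are bounded in terms of $d$ and $\beta$. ∎

### C.2 Proof of the lower bounds in Theorem 3

We fold the cube into $2^d$ overlapping sheets, whose edges are slightly shifted. The shifts are arranged so that two generators differ by a $d$-fold mixed difference, which is concentrated near a single point.

**Construction.** Let $k=1$ for the cube and $k=2$ for the torus. Fix $C^\infty$ functions $\phi,\chi,s$ on $[0,1]$ with the following properties:

- $\phi(1-u)=\phi(u)$, with $\phi(u)=u^k$ on $[0,1/3]$ and $\phi\ge3^{-k}$ on $[1/3,2/3]$;
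- $\chi(1-u)=\chi(u)$ and $0\le\chi\le1$, with $\chi=1$ on $[0,1/8]$ and $\chi=0$ on $[1/4,3/4]$;
- $s(1-u)=-s(u)$ and $|s|\le1$, with $s=1$ on $[0,1/3]$.

For small $t>0$, define $g_+$ and $g_-$ by
$$g_\pm(u)_i=\phi(u_i)+t^k\chi(u_i)\,\frac{1+\epsilon_i}2,\qquad i=1,\dots,d,$$
where $\epsilon_i=s(u_i)$ for $i<d$ and $\epsilon_d=\pm s(u_1)\cdots s(u_{d-1})$. The Hölder norms of $g_\pm$ are bounded uniformly in $t$. For $k=2$, their extensions that are even and 2-periodic in each variable are smooth. Then $u\mapsto g_\pm(2u)$ are smooth maps on the torus, with the same push-forwards as $g_\pm$.

**The push-forwards.** Let $B$ be the set of points with at least one coordinate in $(1/3,2/3)$. Where $u_d$ lies in this interval, $g_+=g_-$. On the rest of $B$, reflect the first such coordinate about $1/2$. This is a measure-preserving involution that exchanges $g_+$ and $g_-$. Thus, both maps send the Lebesgue measure on $B$ to the same measure $\Gamma$.

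Let $\alpha_-$ and $\alpha_+$ be the images of the Lebesgue measure on $[0,1/3]$ under $u^k$ and $u^k+t^k\chi(u)$, respectively. The complement of $B$ consists of $2^d$ boxes, on each of which the signs $\epsilon_i$ are constant. Each sign pattern with product $\pm1$ occurs for $g_\pm$ on exactly two boxes. Hence
$$P_{g_\pm}=\Gamma+2\sum_{\epsilon_1\cdots\epsilon_d=\pm1}\alpha_{\epsilon_1}\otimes\dots\otimes\alpha_{\epsilon_d}.\tag{14}$$

**Hellinger distance.** By (14),
$$P_{g_+}-P_{g_-}=2(\alpha_+-\alpha_-)^{\otimes d},\qquad P_{g_+}+P_{g_-}\ge2(\alpha_++\alpha_-)^{\otimes d}.$$
Identify $\alpha_\pm$ with their densities. Since $(\sqrt x-\sqrt y)^2\le(x-y)^2/(x+y)$, the squared Hellinger distance satisfies
$$H^2(P_{g_+},P_{g_-})\le2\Delta^d,\qquad\Delta=\int\frac{(\alpha_+-\alpha_-)^2}{\alpha_++\alpha_-}.$$

The quantity $\Delta$ is invariant under the change of variable $x\mapsto x^{1/k}$. This change turns $\alpha_-$ into the Lebesgue measure on $[0,1/3]$, and $\alpha_+$ into the image of that measure under $T(u)=(u^k+t^k\chi(u))^{1/k}$. For small $t$, the map $T$ is an increasing bijection from $[0,1/3]$ to $[t,1/3]$, with
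$$u\le T(u)\le u+t,\qquad T'(u)=\frac{u^{k-1}+t^k\chi'(u)/k}{T(u)^{k-1}}.$$
For $u\ge t$, it follows that $T'(u)\ge1/4$ and $|T'(u)-1|\le Ct/u$. The image measure therefore has density $1+O(t/x)$ at every $x\in[2t,1/3]$. Both measures give mass at most $2t$ to $[0,2t]$. Consequently,
$$\Delta\le4t+C\int_{2t}^{1/3}(t/x)^2\,dx\le Ct,\qquad H^2(P_{g_+},P_{g_-})\le Ct^d.$$

**Wasserstein distance.** Let $A=\{x:\max_ix_i<t^k\}$, with $t<1/3$. In (14), only the term $\alpha_-^{\otimes d}$ gives mass to $A$, and this term appears in exactly one of the two distributions. That distribution gives mass at least $(t/2)^d$ to the cube $[0,(t/2)^k]^d$, which is at distance at least $t^k/2$ from the complement of $A$. Thus, for all $p\in[1,\infty]$,
$$W_p(P_{g_+},P_{g_-})\ge\tfrac12\,t^k\,(t/2)^{d/p}.$$

Finally, take $t=cn^{-1/d}$, with $c$ small enough that $H^2(P_{g_+},P_{g_-})\le1/n$. Le Cam's two-point bound (Tsybakov, 2009, Theorem 2.2) shows that the minimax risk is at least a constant times $W_p(P_{g_+},P_{g_-})$. This gives the lower bound $c\,n^{-(k/d+1/p)}$ for $k=1$ and $k=2$. ∎
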